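\documentclass[a4paper,10pt,reqno]{article}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage[citecolor=blue,colorlinks]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\sfd}{\mathsf{d}}
\newcommand{\Mink}{\mathcal{M}}
\newcommand{\Haus}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\abs}[1]{\lvert#1\rvert}
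\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Spectral gap and waist inequalities under Ricci curvature bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that lower Ricci curvature bounds control waists in codimension two, and in no higher codimension. On a closed $n$-manifold with $\Ric\ge n-1$, every continuous map to the plane has a fibre whose normalized $(n-2)$-dimensional size is at least half that of a great $\Sp^{n-2}$ in $\Sp^n$. Under non-negative Bakry--\'Emery curvature, some fibre has size at least a universal multiple of the spectral gap. No volume bound is assumed, and a version for tubular neighbourhoods holds on all compact Ricci limit spaces. In contrast, for $k\ge3$ and $n\ge k+4$ there are closed $n$-manifolds with $\Ric\ge n-1$ and maps to $\R^k$ all of whose fibres are arbitrarily small compared with the volume.
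\end{abstract}

\tableofcontents

\section{Introduction}

A positive lower bound on the Ricci curvature makes a manifold hard to cut. This principle has a spectral form and a geometric form. To recall them, let $\mm$ be the normalized volume of a closed connected Riemannian manifold, let $\lambda_1$ be the first positive eigenvalue of its Laplacian, and let $\Sigma_r$ be the closed $r$-neighbourhood of a set $\Sigma$.

\begin{theorem}\label{thm:classical}
Let $(M^n,g)$ satisfy $\Ric\ge(n-1)g$. Then $\lambda_1\ge n$, with equality only for the unit sphere (Lichnerowicz \cite{Lich}, Obata \cite{Obata}).
\\Moreover, every continuous $f:M\to\R$ has a level set $\Sigma$ such that, for all $r>0$, $\mm(\Sigma_r)$ is at least the normalized volume of the $r$-neighbourhood of an equator in $\Sp^n$ (L\'evy--Gromov \cite[Appendix C]{GroBook}).
\end{theorem}

Both inequalities can be proved by localization, that is, by decomposing the space into geodesic segments which inherit the curvature bound \cite{KlaNeedle,CM}. A quantitative study of this decomposition led Cavalletti, Maggi and Mondino \cite{CMM} to a stable form of the L\'evy--Gromov inequality, and Cavalletti, Mondino and Semola \cite{CMS} to a stable form of Obata's theorem; see also \cite{FGS}. These results concern a single real function, or a single hypersurface, as is natural for a method built on one-dimensional pieces.

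On the round sphere much more is true. Gromov's waist theorem \cite{GroWaist,Mem} says that every continuous $f:\Sp^n\to\R^k$, $k\le n$, has a fibre whose neighbourhoods are at least as large as those of a great $\Sp^{n-k}$. Its proof is a localization with $k$-dimensional pieces, and it depends on the convex geometry of the sphere. The question we address is whether the Ricci curvature and the spectral gap still control fibres when $k\ge2$. We show that they do for $k=2$, with constants independent of the dimension, and that they do not for any $k\ge3$.

We allow a weight. Thus $\mm=e^{-V}\vol$ is a probability measure with $V$ smooth, $\Ric_V=\Ric+\nabla^2V$, and $\lambda_1$ is the spectral gap of the weighted Laplacian. The size of a closed set $\Sigma$ in codimension $k$ is its lower Minkowski content
\[
\Mink_k(\Sigma):=\liminf_{r\to0}\frac{\mm(\Sigma_r)}{\omega_kr^k},
\]
where $\omega_k$ is the volume of the unit ball of $\R^k$. If $V$ is constant and $\Sigma$ is a closed submanifold of codimension $k$, then $\Mink_k(\Sigma)=\Haus^{n-k}(\Sigma)/\vol(M)$. For the unit sphere,
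\begin{equation}\label{eq:model}
\Mink_2(\Sp^{n-2})=\frac{\abs{\Sp^{n-2}}}{\abs{\Sp^n}}=\frac{n-1}{2\pi}.
\end{equation}
All manifolds below are closed, connected and of dimension $n\ge2$.

\begin{theorem}[Waist inequality in codimension two]\label{thm:main}
Assume $\Ric_V\ge Kg$ with $K>0$. Then every continuous $f:M\to\R^2$ has a fibre $\Sigma=f^{-1}(y)$ with
\begin{equation}\label{eq:main}
\Mink_2(\Sigma)\ge\frac1{2\pi}\,\frac{K\lambda_1}{K+\lambda_1}\ge\frac K{4\pi}.
\end{equation}
In particular, if $\Ric\ge(n-1)g$ and $V$ is constant, then $\Mink_2(\Sigma)\ge\frac12\abs{\Sp^{n-2}}/\abs{\Sp^n}$.
\end{theorem}

By \eqref{eq:model}, applied to a linear projection of $\Sp^n$, the bound is optimal in every dimension up to a factor of at most $2$. When the curvature is only non-negative, the spectral gap takes over the role of $K$.

\begin{theorem}[The spectral gap bounds the waist]\label{thm:gap}
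There is a universal constant $c>0$ such that, if $\Ric_V\ge0$, every continuous $f:M\to\R^2$ has a fibre $\Sigma$ with
\begin{equation}\label{eq:gap}
\Mink_2(\Sigma)\ge c\,\lambda_1 .
\end{equation}
If $V$ is constant, the same fibre satisfies $\Haus^{n-2}(\Sigma)\ge c(n)\,\lambda_1\vol(M)$, with $c(n)>0$, and
\begin{equation}\label{eq:tubes}
\mm(\Sigma_r)\ge c\min\Big\{1,\frac{\lambda_1r^2}{\sqrt n}\Big\}\qquad\text{for all }r>0.
\end{equation}
\end{theorem}

\begin{remark}
If $\Ric\ge(n-1)g$, then \eqref{eq:tubes} and Lichnerowicz's bound give $\mm(\Sigma_r)\ge c$ for $r=n^{-1/4}$. By the L\'evy--Gromov inequality, the $2n^{-1/4}$-neighbourhood of $\Sigma$ then has measure tending to $1$ as $n\to\infty$, uniformly in $M$ and $f$. So the measure concentrates near a single fibre of any continuous map to the plane.
\end{remark}

If the constants may depend on the dimension, any lower Ricci bound is enough, and the space may be singular.

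\begin{theorem}\label{thm:general}
For $n\ge2$ and $\Lambda\ge0$ there is $c=c(n,\Lambda)>0$ with the following property. If $M^n$ has diameter $D$, $\Ric\ge-\Lambda D^{-2}g$ and $V$ is constant, then every continuous $f:M\to\R^2$ has a fibre $\Sigma$ with
\begin{equation}\label{eq:general}
\Haus^{n-2}(\Sigma)\ge c\,\frac{\vol(M)}{D^2}\qquad\text{and}\qquad\mm(\Sigma_r)\ge c\,\frac{r^2}{D^2}\quad\text{for }0<r\le D.
\end{equation}
The second estimate also holds on every measured Gromov--Hausdorff limit of such manifolds, collapsed or not, of diameter $D\in(0,\infty)$.
\end{theorem}

None of these statements has an analogue in higher codimension, whatever the constants.

\begin{theorem}[Failure in codimension at least three]\label{thm:counter}
Let $k\ge3$, $n\ge k+4$ and $\eps>0$. On $M=\Sp^3\times\Sp^2\times\Sp^{n-5}$ there are a smooth metric with $\Ric\ge(n-1)g$ and a Lipschitz map $f:M\to\R^k$ such that, for every $y\in\R^k$,
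\[
\Haus^{n-k}(f^{-1}(y))\le\eps\,\vol(M)\qquad\text{and}\qquad\Mink_k(f^{-1}(y))\le\eps .
\]
\end{theorem}

We now place these results among earlier ones.
\begin{enumerate}
\item Waist inequalities in all codimensions are known for spheres and Gaussian measures \cite{GroWaist,Mem} and for convex bodies \cite{KlaWaist}. Under positive \emph{sectional} curvature one can bound the volume of fibres by combining Almgren's min-max theory with the Heintze--Karcher inequality \cite{HK}; see \cite{GroWaist}. That inequality needs more than a Ricci bound as soon as the codimension exceeds one.
\item Klartag \cite[Chapter 6]{KlaNeedle} proposed extending localization by optimal transport to leaves of higher dimension. The conjectured mass balance condition fails already in Euclidean space \cite{Cio}. Theorem \ref{thm:counter} shows that, under Ricci bounds, no method can yield a waist inequality beyond codimension two.
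\item Buser's inequality \cite{Bus}, in the dimension-free form due to Ledoux \cite{Led}, bounds the isoperimetric constant from below by $c\sqrt{\lambda_1}$ when the curvature is non-negative. Inequality \eqref{eq:gap} is its counterpart in codimension two. For surfaces it is a bound on $\lambda_1$ times the area, in the spirit of Hersch \cite{Her}.
\item Uniform waist inequalities in codimension two were obtained by Bader and Sauer \cite{BS} for the finite covers of a manifold whose fundamental group has property (T), and by Fr\k{a}czyk and Lowe \cite{FL} for octonionic hyperbolic manifolds. Their hypotheses and methods differ from ours.
\end{enumerate}
To our knowledge, Theorems \ref{thm:main}, \ref{thm:gap} and \ref{thm:general} are the first waist inequalities in codimension greater than one that require only a Ricci bound and are uniform under collapse. We do not know whether $K/4\pi$ in \eqref{eq:main} can be replaced by the spherical value $K/2\pi$, or whether the factor $\sqrt n$ in \eqref{eq:tubes} can be removed. Nor do we treat curvature-dimension spaces that are not limits of manifolds.

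\subsection*{An overview of the proof}

The complement of a fibre $\Sigma=f^{-1}(y)$ carries the circle-valued map $(f-y)/\abs{f-y}$. We correct its phase so that the new map $v=e^{i\theta}$ approximately solves the minimal surface equation
\[
\dive X=0,\qquad X=\frac{\nabla\theta}{\sqrt{s^2+\abs{\nabla\theta}^2}},
\]
where $s>0$ is a parameter. The field $X$ is bounded and divergence free. Bochner's formula for such a field, tested with a function $\chi$ that vanishes near $\Sigma$, gives
\begin{equation}\label{eq:sketch}
\int\chi\Big(\big|\nabla\abs X\big|^2+\Ric_V(X,X)\Big)\,d\mm\le\int\nabla^2\chi(X,X)\,d\mm .
\end{equation}
Codimension two enters here. One can take $\chi$ with Hessian at most about $2/r^2$, and equal to $1$ outside $\Sigma_r$. The right-hand side is then asymptotically at most $2\pi\Mink_2(\Sigma)$.

If $\Sigma$ is small and $K>0$, it follows that $\abs X$ is small in $W^{1,2}$. The phase $\theta$ can vary quickly only where $\abs X$ is close to $1$. Hence $(1-\abs X)v$ has small Dirichlet energy, while its modulus is close to $1$ on most of $M$. The two parameters in $y$ allow us to give this function mean zero, and this contradicts the spectral gap. Without positive curvature, a continuity argument in $y$ keeps $X$ small.

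The families $(f-y)/\abs{f-y}$ were used by Stern \cite{Stern} in the min-max theory of the Ginzburg--Landau energy, and the balancing of $y$ is a form of Hersch's trick \cite{Her}. The identity behind \eqref{eq:sketch} is due to Yano \cite{Yano}. Related second order estimates for the flux of a quasilinear equation are found in \cite{CiMa}. The new step is to combine these tools with a Lagrangian of linear growth. This makes the right-hand side of \eqref{eq:sketch} independent of how fast $f$ winds around $\Sigma$.

For Theorem \ref{thm:counter} we shrink the fibres of $\Sp^3\times\Sp^2\to\Sp^3$ over a fine net of points. This is compatible with a Ricci bound because the base has dimension three, a mechanism familiar from \cite{ShaYang,HNW,Zhou}. We then bend the fibres of a map so that they mostly lie over the net, adapting an idea of Guth \cite{Guth}.

\section{Background material}\label{S:back}

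In this section we fix notation and recall the analytic facts that will be used. Integrals and $L^p$ norms are taken with respect to $\mm$, and $h_M:=\int h\,d\mm$. We identify $1$-forms with vector fields and $\R^2$ with $\C$. The divergence is the weighted one, $\dive Z=e^V\dive_g(e^{-V}Z)$.

\subsection{Spectral gap, Sobolev inequality and heat flow}

For every real or complex Lipschitz function $h$,
\begin{equation}\label{eq:poincare}
\norm{h-h_M}_2\le\lambda_1^{-1/2}\norm{\nabla h}_2 .
\end{equation}
If $\Ric_V\ge Kg$ with $K>0$, the weighted Lichnerowicz inequality gives $\lambda_1\ge K$ \cite{BE}. Under the assumptions of Theorem \ref{thm:general}, Gallot's Sobolev inequality \cite{Gal} gives, for real Lipschitz $h$,
\begin{equation}\label{eq:gallot}
\norm{h-h_M}_{2n/(n-1)}\le S(n,\Lambda)\,D\,\norm{\nabla h}_2 .
\end{equation}

Suppose now that $V$ is constant and $\Ric\ge-Kg$ with $K\ge0$. Put
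\begin{equation}\label{eq:L}
L:=n+\sqrt{(n-1)K}\,\diam(M),
\end{equation}
and let $P_t$ be the heat semigroup. Laplacian comparison gives $\Delta\sfd_p^2\le2L$ in the sense of distributions, so $P_t(\sfd_p^2)(p)\le2Lt$ for every $p$. Hence a $1$-Lipschitz function $h$ satisfies
\begin{equation}\label{eq:heat1}
\abs{P_th-h}\le\sqrt{2Lt}\qquad\text{everywhere}.
\end{equation}
The spectral theorem gives $\norm{\nabla P_th}_2\le\norm{\nabla h}_2$ and $\norm{\Delta P_th}_2^2\le t^{-1}\norm{\nabla h}_2^2$. By the integrated Bochner formula,
\begin{equation}\label{eq:heat2}
\norm{\nabla^2P_th}_2^2\le(t^{-1}+K)\norm{\nabla h}_2^2 .
\end{equation}

\subsection{Cut-offs and divergence-free vector fields}

A function $\chi$ on $M$ is \emph{semiconcave} if, for some constant $A$, the function $t\mapsto\chi(\gamma(t))-At^2/2$ is concave along every unit speed geodesic $\gamma$. Such a function is Lipschitz and twice differentiable almost everywhere, with $\nabla^2\chi\le Ag$. Its distributional Hessian is a measure. The absolutely continuous part of this measure is the pointwise Hessian, and the singular part is negative semidefinite.

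\begin{definition}\label{def:cutoff}
A \emph{cut-off} for a compact set $\Sigma\subset M$ is a triple $(\chi,\kappa,\eta)$ such that:
\begin{itemize}
\item $\chi:M\to[0,1]$ is semiconcave and vanishes in a neighbourhood of $\Sigma$;
\item $\kappa\ge0$ is a bounded Borel function and $\nabla^2\chi\le\kappa g$ almost everywhere;
\item $\eta$ is Lipschitz and $0\le\eta\le\sqrt\chi$.
\end{itemize}
\end{definition}

\begin{lemma}\label{lem:yano}
Let $\chi$ and $\kappa$ be as above, and let $Z$ be a smooth vector field with $\dive Z=0$. Then
\[
\int\chi\big(\tr(\nabla Z\circ\nabla Z)+\Ric_V(Z,Z)\big)\,d\mm\le\int\kappa\abs Z^2\,d\mm .
\]
\end{lemma}

\begin{proof}
Commuting covariant derivatives gives, for any smooth field,
\[
\dive(\nabla_ZZ)=\tr(\nabla Z\circ\nabla Z)+\Ric_V(Z,Z)+Z(\dive Z).
\]
The left-hand side of the lemma therefore equals $-\int\langle\nabla\chi,\nabla_ZZ\rangle\,d\mm$. We have $\nabla^2\chi(Z,Z)=Z(Z\chi)-\langle\nabla\chi,\nabla_ZZ\rangle$ as distributions, and $Z(Z\chi)$ has zero integral against $\mm$ because $\dive Z=0$. So the same quantity is the integral of the measure $e^{-V}\nabla^2\chi(Z,Z)$, which is at most $\int\kappa\abs Z^2\,d\mm$.
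\end{proof}

\section{Estimates for circle-valued maps}\label{S:circle}

In this section we attach to a map $f:M\to\C$ and a point $y\in\C$ a divergence-free vector field, and we prove a precise form of \eqref{eq:sketch}. No curvature assumption is made here.

\subsection{The variational problem}

Let $f:M\to\C$ be \emph{smooth}, and fix $\eps\in(0,1)$ and $s,\delta\in(0,1]$. Choose a smooth $b:[0,\infty)\to[0,1]$ with $b=0$ on $[0,1/2]$ and $b=1$ on $[1,\infty)$. For $y\in\C$ set
\[
\beta_y:=(f-y)^*\big(b(\abs z/\eps)\,d\arg z\big),\qquad u_y:=\frac{f-y}{\max\{\abs{f-y},\eps\}},\qquad\Omega_y:=\{\abs{f-y}>\eps\}.
\]
The $1$-form $\beta_y$ is smooth on all of $M$. On $\Omega_y$ it is closed, and $du_y=iu_y\beta_y$ there.

Consider the Lagrangian and its gradient
\[
F(q):=\sqrt{s^2+\abs q^2}+\frac\delta2\abs q^2,\qquad A(q):=\frac q{\sqrt{s^2+\abs q^2}}+\delta q .
\]
They satisfy $\delta\,\mathrm{Id}\le DA\le(s^{-1}+\delta)\,\mathrm{Id}$. Hence $\int F(\beta_y+d\psi)\,d\mm$ has a unique minimizer $\psi_y$ among real functions $\psi\in W^{1,2}(M)$ with $\psi_M=0$. Its Euler--Lagrange equation is a uniformly elliptic scalar equation in divergence form, with smooth coefficients of linear growth in $d\psi$. By the De Giorgi--Nash and Schauder theories, $\psi_y$ is smooth \cite[Chapter 4]{LU}. Define
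\[
\alpha_y:=\beta_y+d\psi_y,\qquad X_y:=A(\alpha_y),\qquad v_y:=u_ye^{i\psi_y},
\]
\[
\xi_y:=\min\{\abs{X_y},1\},\qquad\zeta_y:=1-\xi_y .
\]
We drop the index $y$ when it is fixed. The functions $\xi$ and $\zeta$ are Lipschitz, and
\begin{equation}\label{eq:basic}
\dive X=0\ \text{ and }\ \abs v\le1\ \text{ on }M,\qquad d\alpha=0,\ \ \abs v=1,\ \ dv=iv\alpha\ \text{ on }\Omega.
\end{equation}
We will use the pointwise inequalities
\begin{equation}\label{eq:elementary}
\xi\le\abs X\le\xi+\delta\abs\alpha,\qquad\abs X\le(s^{-1}+\delta)\abs\alpha,\qquad\zeta\abs\alpha\le s\,\xi .
\end{equation}
The first two are immediate. For the third, put $t=\abs\alpha$ and $W=\sqrt{s^2+t^2}$. Then $\xi\ge t/W$, so $\zeta\le1-t/W\le s/W$ and $\zeta t\le st/W\le s\xi$.

Comparing $\psi_y$ with the zero function gives
\begin{equation}\label{eq:energy}
\delta\norm{\alpha_y}_2^2\le2\int F(\beta_y)\,d\mm\le C(f,\eps),
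\end{equation}
where the constant does not depend on $y$, $s$ or $\delta$.

\begin{lemma}\label{lem:balance}
Let $R=1+\max\abs f$. The function $y\mapsto\norm{\xi_y}_2$ is continuous and vanishes when $\abs y=R$. Moreover, there is $y$ with $\abs y<R$ and
\begin{equation}\label{eq:balance}
\int\zeta_yv_y\,d\mm=0 .
\end{equation}
\end{lemma}

\begin{proof}
Test the equations for $y$ and $y'$ with $\psi_y-\psi_{y'}$ and subtract. This gives
\[
\delta\norm{\alpha_y-\alpha_{y'}}_2^2\le\int\langle X_y-X_{y'},\beta_y-\beta_{y'}\rangle\,d\mm\le(s^{-1}+\delta)\norm{\alpha_y-\alpha_{y'}}_2\norm{\beta_y-\beta_{y'}}_2 .
\]
Thus $\alpha_y$, $\psi_y$, $\xi_y$ and $v_y$ depend continuously on $y$ in $L^2$. In particular $\Phi(y):=\int\zeta_yv_y\,d\mm$ is continuous.

Let $\abs y=R$. Then $\Omega_y=M$ and $1-f/y$ has positive real part. So $u_y=-(y/R)e^{i\vartheta}$ for a smooth $\vartheta:M\to(-\pi/2,\pi/2)$, and $\beta_y=d\vartheta$. The minimizer is $\psi_y=\vartheta_M-\vartheta$. Hence $\alpha_y=0$, $\xi_y=0$ and $\Phi(y)=-(y/R)e^{i\vartheta_M}$, with $\abs{\vartheta_M}<\pi/2$. It follows that $\Phi$ has degree one on the circle $\abs y=R$, so it vanishes somewhere inside.
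\end{proof}

\subsection{The Bochner inequality}

\begin{proposition}\label{prop:bochner}
Let $\chi:M\to[0,1]$ be semiconcave with $\supp\chi\subset\Omega$, and let $\nabla^2\chi\le\kappa g$ almost everywhere, with $\kappa\ge0$ bounded. Then
\[
\int\chi\big(\abs{\nabla\xi}^2+\Ric_V(X,X)\big)\,d\mm\le\int\kappa\,(1+\delta\abs\alpha)^2\,d\mm .
\]
\end{proposition}

\begin{proof}
We have $\abs X\le1+\delta\abs\alpha$ and $\abs{\nabla\xi}\le\abs{\nabla\abs X}$. By Lemma \ref{lem:yano}, it suffices to show that
\begin{equation}\label{eq:kato}
\tr(\nabla X\circ\nabla X)\ge\big|\nabla\abs X\big|^2\qquad\text{almost everywhere on }\Omega .
\end{equation}
On $\Omega$ the tensor $S=\nabla\alpha$ is symmetric, because $\alpha$ is closed. At a point where $\alpha\ne0$, take an orthonormal basis with $e_n=\alpha/\abs\alpha$, and put $W=\sqrt{s^2+\abs\alpha^2}$. In this basis $DA(\alpha)$ is diagonal, with entries
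\[
a_1=\dots=a_{n-1}=\frac1W+\delta\ \ge\ a_n=\frac{s^2}{W^3}+\delta>0 .
\]
Then $\nabla_iX_j=a_jS_{ij}$ and $\nabla_i\abs X=a_nS_{in}$. Therefore
\[
\tr(\nabla X\circ\nabla X)=\sum_{i,j}a_ia_jS_{ij}^2\ge a_n^2\sum_iS_{in}^2=\big|\nabla\abs X\big|^2 .
\]
Where $\alpha=0$, the map $DA$ is a multiple of the identity, so the left-hand side of \eqref{eq:kato} is non-negative. The right-hand side vanishes almost everywhere on that set.
\end{proof}

The other estimate we need is a direct consequence of \eqref{eq:basic} and \eqref{eq:elementary}. Let $\eta:M\to[0,1]$ be Lipschitz with $\supp\eta\subset\Omega$. Then $w:=\eta\zeta v$ is Lipschitz on $M$, and
\begin{equation}\label{eq:w}
\abs w=\eta\zeta,\qquad dw=v\,d(\eta\zeta)+iw\alpha,\qquad\norm{\nabla w}_2\le\norm{\nabla(\eta\zeta)}_2+s\norm\xi_2 .
\end{equation}
If in addition \eqref{eq:balance} holds, then $w_M=\int(\eta-1)\zeta v\,d\mm$, and so
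\begin{equation}\label{eq:mean}
\abs{w_M}\le\norm{1-\eta}_2 .
\end{equation}

\subsection{Approximation of continuous maps}\label{Ss:approx}

Let now $f:M\to\C$ be merely continuous, and let $(s_j)$ be a sequence in $(0,1]$. Choose smooth maps $f_j\to f$ uniformly and numbers $\eps_j\in(0,1)$ tending to $0$. By \eqref{eq:energy} we can then choose $\delta_j\in(0,1]$ so small that the construction with data $(f_j,\eps_j,s_j,\delta_j)$ satisfies $\delta_j\norm{\alpha_y}_2\le1/j$ for all $y$.

Suppose that points $y_j$ with $\abs{y_j}\le1+\max\abs{f_j}$ have been selected. We write $\alpha_j,X_j,v_j,\xi_j,\zeta_j,\Omega_j$ for the corresponding objects. After passing to a subsequence, $y_j\to y$. Set $\Sigma:=f^{-1}(y)$.

\begin{lemma}\label{lem:limit}
We have $\norm{\,\abs{X_j}-\xi_j}_2\to0$. If $(\chi,\kappa,\eta)$ is any cut-off for $\Sigma$, then $\supp\eta\subset\supp\chi\subset\Omega_j$ for large $j$, and
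\[
\limsup_{j\to\infty}\int\chi\big(\abs{\nabla\xi_j}^2+\Ric_V(X_j,X_j)\big)\,d\mm\le\int\kappa\,d\mm .
\]
\end{lemma}

\begin{proof}
The first claim follows from \eqref{eq:elementary}. The function $\abs{f-y}$ has a positive lower bound on the compact set $\supp\chi$, which gives the inclusion. The last claim follows from Proposition \ref{prop:bochner}, since $\kappa$ is bounded and $\delta_j\norm{\alpha_j}_2\to0$.
\end{proof}

Note that the fibre $\Sigma$ is chosen before the cut-off. This is why one fibre will serve for all radii at once.

\section{Waist inequalities in codimension two}\label{S:waist}

We first show that some fibre admits no cut-off with $\kappa$, $\nabla\eta$ and $1-\eta$ all small. We then construct such cut-offs for any set that is small in one of the senses of the introduction.

\subsection{Positive curvature}

\begin{proposition}\label{prop:positive}
Assume $\Ric_V\ge Kg$ with $K>0$. Every continuous $f:M\to\C$ has a fibre all of whose cut-offs satisfy
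\begin{equation}\label{eq:positive}
1\le2\norm{1-\eta}_2+\lambda_1^{-1/2}\norm{\nabla\eta}_2+\Big(\frac1{\lambda_1}+\frac1K\Big)^{1/2}\Big(\int\kappa\,d\mm\Big)^{1/2}.
\end{equation}
\end{proposition}

\begin{proof}
Use Section \ref{Ss:approx} with $s_j\to0$, selecting $y_j$ so that \eqref{eq:balance} holds. Let $(\chi,\kappa,\eta)$ be a cut-off for the limit fibre. Since $\eta^2\le\chi$ and $\xi_j\le\abs{X_j}$, Lemma \ref{lem:limit} gives
\begin{equation}\label{eq:pos1}
\limsup_{j\to\infty}\big(\norm{\eta\nabla\xi_j}_2^2+K\norm{\eta\xi_j}_2^2\big)\le\int\kappa\,d\mm .
\end{equation}
For large $j$ we apply \eqref{eq:poincare} to $w=\eta\zeta_jv_j$. By \eqref{eq:w} and \eqref{eq:mean},
\[
\norm{\eta\zeta_j}_2\le\norm{1-\eta}_2+\lambda_1^{-1/2}\big(\norm{\nabla\eta}_2+\norm{\eta\nabla\xi_j}_2+s_j\big).
\]
Since $1=(1-\eta)+\eta\zeta_j+\eta\xi_j$, it follows that
\[
1\le2\norm{1-\eta}_2+\lambda_1^{-1/2}\big(\norm{\nabla\eta}_2+s_j\big)+\lambda_1^{-1/2}\norm{\eta\nabla\xi_j}_2+\norm{\eta\xi_j}_2 .
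\]
Apply the Cauchy--Schwarz inequality to the last two terms, let $j\to\infty$, and use \eqref{eq:pos1}.
\end{proof}

\subsection{Arbitrary lower bounds}

When the curvature is not positive, Proposition \ref{prop:bochner} no longer makes $X$ small. We impose smallness through the choice of $y$ instead.

\begin{proposition}\label{prop:general}
Let $p\in[2,\infty)$ and $K\ge0$, with $K=0$ if $p=2$. There is $c=c(p,K)>0$ with the following property. Assume that $\Ric_V\ge-Kg$ and that
\begin{equation}\label{eq:sobolev}
\norm{h-h_M}_p\le\norm{\nabla h}_2\qquad\text{for all real Lipschitz }h.
\end{equation}
Then every continuous $f:M\to\C$ has a fibre all of whose cut-offs satisfy
\begin{equation}\label{eq:cost}
\Big(\int\kappa\,d\mm\Big)^{1/2}+\norm{\nabla\eta}_2+\norm{1-\eta}_2\ge c .
\end{equation}
\end{proposition}

\begin{proof}
Let $\tau\in(0,1/4)$ be a small number, to be fixed in terms of $p$ and $K$. We prove the statement with $c=\tau^2$. The letter $C$ denotes constants depending only on $K$. Note that \eqref{eq:sobolev} implies $\lambda_1\ge1$.

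\smallskip
\textbf{Step 1.} \emph{Choice of the fibre.}\\
Use Section \ref{Ss:approx} with $s_j=1$. For each $j$, Lemma \ref{lem:balance} and the intermediate value theorem provide $y_j$ satisfying one of the following:
\begin{itemize}
\item[(a)] $\norm{\xi_j}_2=\tau$;
\item[(b)] $\norm{\xi_j}_2<\tau$ and \eqref{eq:balance} holds.
\end{itemize}
Indeed, if $\norm{\xi_y}_2$ never takes the value $\tau$ on the closed disc of Lemma \ref{lem:balance}, then it is smaller than $\tau$ throughout that disc.

Suppose that the limit fibre has a cut-off for which the left-hand side of \eqref{eq:cost} is less than $\tau^2$. By Lemma \ref{lem:limit}, for large $j$,
\[
\norm{\eta\nabla\xi_j}_2^2\le K\tau^2+2\tau^4 .
\]
Fix such a $j$ and drop the index. Then
\begin{equation}\label{eq:E}
\max\big\{\norm{\nabla(\eta\xi)}_2,\norm{\nabla(\eta\zeta)}_2\big\}\le E:=\sqrt K\,\tau+3\tau^2\le C\tau .
\end{equation}

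\smallskip
\textbf{Step 2.} \emph{The function $w=\eta\zeta v$ is close to a unit constant.}\\
By \eqref{eq:poincare}, \eqref{eq:w} and \eqref{eq:E}, we have $\norm{w-w_M}_2\le C\tau$. Also
\[
\norm{1-\abs w}_2\le\norm{1-\eta}_2+\norm\xi_2\le2\tau .
\]
Hence $\big|1-\abs{w_M}\big|\le C\tau$. In case (b), \eqref{eq:mean} gives $\abs{w_M}\le\tau^2$, which is a contradiction for small $\tau$. So (a) holds. Multiplying $v$ by a constant of modulus one preserves \eqref{eq:basic}, so we may assume that $w_M>0$. Then $\norm{w-1}_2\le C\tau$, and the set
\[
B:=\{\abs{w-1}>\sqrt\tau\}
\]
satisfies $\mm(B)\le C\tau$.

\smallskip
\textbf{Step 3.} \emph{The function $\xi$ does not concentrate on $B$.}\\
We have $(\eta\xi)_M\le\tau$. By H\"older's inequality, \eqref{eq:sobolev} and \eqref{eq:E},
\[
\norm\xi_{L^2(B)}\le\norm{1-\eta}_2+\norm{\eta\xi}_{L^2(B)}\le\tau^2+\mm(B)^{1/2}\tau+\mm(B)^{1/2-1/p}E .
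\]
Therefore
\begin{equation}\label{eq:omega}
\norm\xi_{L^2(B)}\le\omega\tau,
\end{equation}
where $\omega=\omega(\tau,p,K)\to0$ as $\tau\to0$. For $p>2$ this follows from $\mm(B)\le C\tau$. For $p=2$ it follows from $K=0$, which gives $E=3\tau^2$.

\smallskip
\textbf{Step 4.} \emph{Conclusion.}\\
Test $\dive X=0$ with $\im w$. By \eqref{eq:w}, and since $\langle X,\alpha\rangle=\abs X\abs\alpha$,
\begin{equation}\label{eq:test}
\int\re w\,\abs X\abs\alpha\,d\mm=-\int\im v\,\langle X,\nabla(\eta\zeta)\rangle\,d\mm .
\end{equation}
Both integrands vanish almost everywhere on $\{\eta\zeta=0\}$, and elsewhere $\abs X=\xi$. Outside $B$ we have $\re w\ge1/2$ and $\abs{\im v}=\abs{\im w}/\abs w\le2\sqrt\tau$. By \eqref{eq:elementary}, we have $\abs\alpha\ge\xi/2$ and $\abs w\abs\alpha\le\xi$ everywhere.

By (a) and \eqref{eq:omega}, the left-hand side of \eqref{eq:test} is thus at least
\[
\frac14\int_{M\setminus B}\xi^2\,d\mm-\int_B\xi^2\,d\mm\ge\frac{1-5\omega^2}4\,\tau^2 .
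\]
The right-hand side is at most
\[
\big(2\sqrt\tau\,\norm\xi_2+\norm\xi_{L^2(B)}\big)E\le C(2\sqrt\tau+\omega)\,\tau^2 .
\]
These bounds are incompatible when $\tau$ is small enough in terms of $p$ and $K$.
\end{proof}

The fibres in Propositions \ref{prop:positive} and \ref{prop:general} are non-empty, because $(1,0,1)$ is a cut-off for the empty set.

\subsection{Construction of cut-offs}

\begin{lemma}\label{lem:cutoffs}
Let $\Sigma\subset M$ be compact and non-empty.
\begin{itemize}
\item[(i)] If $\Mink_2(\Sigma)<\infty$, there is a sequence of cut-offs for $\Sigma$ along which
\[
\int\kappa\,d\mm\to2\pi\Mink_2(\Sigma),\qquad\norm{\nabla\eta}_2+\norm{1-\eta}_2\to0 .
\]
\item[(ii)] If $V$ is constant and $\Haus^{n-2}(\Sigma)<\infty$, there is a sequence of cut-offs along which
\[
\limsup\int(\kappa+\abs{\nabla\eta}^2)\,d\mm\le C(n)\frac{\Haus^{n-2}(\Sigma)}{\vol(M)},\qquad\norm{1-\eta}_2\to0 .
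\]
\item[(iii)] Let $V$ be constant and $\Ric\ge-Kg$ with $K\ge0$, and let $L$ be as in \eqref{eq:L}. For every $r>0$ there is a cut-off with
\[
\int(\kappa+\abs{\nabla\eta}^2)\,d\mm\le C\sqrt{L+Kr^2}\;\frac{\mm(\Sigma_r)}{r^2},\qquad\norm{1-\eta}_2^2\le\mm(\Sigma_r),
\]
where $C$ is universal.
\end{itemize}
\end{lemma}

\begin{proof}
\textbf{Step 1.} \emph{A family of semiconcave functions.}\\
Since $M$ is smooth and compact, for all small $r$ and all $p\in M$ we have
\[
\nabla^2\sfd_p\le\frac{1+\theta(r)}{\sfd_p}\,(g-d\sfd_p\otimes d\sfd_p)\qquad\text{on }B_{2r}(p)\setminus\{p\},
\]
where $0\le\theta(r)\le1$ and $\theta(r)\to0$ as $r\to0$. For $0<a<r$, the function $(\sfd_p-a)_+^2$ is then $C^{1,1}$ on $B_{2r}(p)$, with Hessian at most $2(1+\theta(r))g$. Semiconcavity with a given constant is preserved by infima. Hence, for any non-empty compact set $T$,
\[
\chi_{T,a,r}:=\min\Big\{1,\frac{(\sfd_T-a)_+^2}{(r-a)^2}\Big\}
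\]
is semiconcave on $M$. It vanishes on $T_a$, equals $1$ outside $T_r$, and satisfies almost everywhere
\begin{equation}\label{eq:hesschi}
\nabla^2\chi_{T,a,r}\le\frac{2(1+\theta(r))}{(r-a)^2}\,\mathbf 1_{T_r}\,g .
\end{equation}

\smallskip
\textbf{Step 2.} \emph{Proof of (i).}\\
Choose radii with $r_{i+1}<r_i/2$ and $\mm(\Sigma_{r_i})/(\pi r_i^2)\to\Mink_2(\Sigma)$. The functions $\eta_i:=\min\{1,(2\sfd_\Sigma/r_i-1)_+\}$ have uniformly bounded Dirichlet energy, and their gradients have disjoint supports. So
\[
\eta:=\frac1N\sum_{i=N+1}^{2N}\eta_i
\]
satisfies $\norm{\nabla\eta}_2^2=O(1/N)$ and $\norm{1-\eta}_2^2\le\mm(\Sigma_{r_N})\to0$ as $N\to\infty$.

Put $r=r_{2N+1}$ and $\chi:=\chi_{\Sigma,r/N,r}$, with $N\ge2$. Then $\eta=0$ on $\Sigma_r$, and so $\eta\le\sqrt\chi$. Taking for $\kappa$ the coefficient in \eqref{eq:hesschi}, we get $\int\kappa\,d\mm\to2\pi\Mink_2(\Sigma)$.

\smallskip
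\textbf{Step 3.} \emph{Proof of (ii).}\\
Given a small $\rho>0$, cover $\Sigma$ by finitely many open balls $B_{r_i}(p_i)$ with $r_i\le\rho$ and $\sum r_i^{n-2}\le C(n)\Haus^{n-2}(\Sigma)+\rho$. Set
\[
\chi:=\min_i\chi_{\{p_i\},r_i,2r_i},\qquad\eta:=\sqrt\chi,\qquad\kappa:=\sum_i4r_i^{-2}\mathbf 1_{\overline B_{2r_i}(p_i)} .
\]
At each point $\chi$ is touched from above by one of the functions in the minimum, so \eqref{eq:hesschi} gives $\nabla^2\chi\le\kappa g$ almost everywhere. Moreover $\eta$ is Lipschitz, $\abs{\nabla\eta}^2\le\kappa$, and $(1-\eta)^2\le\rho^2\kappa$. For small $\rho$ we have $\vol(B_{2r_i}(p_i))\le C(n)r_i^n$, and the claim follows by letting $\rho\to0$.

\smallskip
\textbf{Step 4.} \emph{Proof of (iii).}\\
We smooth the distance by the heat flow, as in \cite{MN}. Let $h_0:=\min\{\sfd_\Sigma,r\}$, so that $\norm{\nabla h_0}_2^2\le\mm(\Sigma_r)$. Let $h:=P_th_0$ with $t=r^2/(128L)$. By \eqref{eq:heat1}, $h\le r/8$ on $\Sigma$ and $h\ge7r/8$ outside $\Sigma_r$.

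Fix a smooth $\vartheta:\R\to[0,1]$ that vanishes on $(-\infty,1/4]$ and equals $1$ on $[3/4,\infty)$. Set $\eta:=\vartheta(h/r)$ and $\chi:=\eta^2$, and let $\kappa$ be the operator norm of $\nabla^2\chi$. This is a cut-off with $\eta=1$ outside $\Sigma_r$, and
\[
\kappa+\abs{\nabla\eta}^2\le C\big(r^{-2}\abs{\nabla h}^2+r^{-1}\abs{\nabla^2h}\big)\mathbf 1_{\Sigma_r}.
\]
Integrate, and use $\norm{\nabla h}_2^2\le\mm(\Sigma_r)$, the Cauchy--Schwarz inequality and \eqref{eq:heat2}.
\end{proof}

\subsection{Proof of the waist inequalities}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\Sigma$ be the fibre given by Proposition \ref{prop:positive}. We may assume $\Mink_2(\Sigma)<\infty$. Inserting the cut-offs of Lemma \ref{lem:cutoffs}(i) in \eqref{eq:positive} gives
\[
1\le\Big(\frac1{\lambda_1}+\frac1K\Big)\,2\pi\Mink_2(\Sigma).
\]
This is the first inequality in \eqref{eq:main}. The second follows from $\lambda_1\ge K$, and the last assertion from \eqref{eq:model}.
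\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gap}]
The statement is invariant under scaling, so assume $\lambda_1=1$. Proposition \ref{prop:general} applies with $p=2$ and $K=0$, and gives a fibre satisfying \eqref{eq:cost} with a universal constant. Parts (i) and (ii) of Lemma \ref{lem:cutoffs} give \eqref{eq:gap} and the bound on the Hausdorff measure. Part (iii), with $L=n$, gives
\[
\mm(\Sigma_r)\Big(1+\frac{\sqrt n}{r^2}\Big)\ge c
\]
for a universal $c>0$ and all $r>0$. This implies \eqref{eq:tubes}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}]
Rescale the metric so that $S(n,\Lambda)D=1$ in \eqref{eq:gallot}. Then $D$, $K=\Lambda D^{-2}$ and $L$ depend only on $n$ and $\Lambda$. Proposition \ref{prop:general} applies with $p=2n/(n-1)>2$. Parts (ii) and (iii) of Lemma \ref{lem:cutoffs} give \eqref{eq:general}.

Now let $(Y,\sfd,\mm)$ be a limit of such manifolds $(M_j,\mm_j)$, and let $f:Y\to\R^2$ be continuous. Realize the convergence inside a compact metric space, so that $M_j\to Y$ in the Hausdorff distance and $\mm_j\to\mm$ weakly. Extend $f$ continuously to this space. Let $\Sigma^j=M_j\cap f^{-1}(y_j)$ be a fibre satisfying \eqref{eq:general}. Along a subsequence $y_j\to y$, and we set $\Sigma=Y\cap f^{-1}(y)$.

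By compactness, for each $\rho>0$ we have $\Sigma^j\subset\Sigma_\rho$ for large $j$, where neighbourhoods are taken in the ambient space. Since $\Sigma_{r+\rho}$ is closed and $\diam(M_j)\to D$, for $r<D$ we obtain
\[
\mm(\Sigma_{r+\rho})\ge\limsup_{j\to\infty}\mm_j(\Sigma^j_r)\ge c\,r^2/D^2 .
\]
Letting $\rho\to0$ gives the claim for $r<D$. The case $r=D$ follows by monotonicity.
\end{proof}

\section{Counterexamples in codimension at least three}\label{S:counter}

We first construct the metrics and then the maps. In this section $g_0$ is the unit round metric on $\Sp^3$, and all derivatives and distances on $\Sp^3$ refer to $g_0$ unless stated otherwise.

\subsection{Shrinking the fibres over a finite set}

\begin{lemma}\label{lem:metric}
Let $P\subset\Sp^3$ be finite and non-empty, and let $T>1$. There are a smooth function $U\ge1$ on $\Sp^3$, with $U>T$ on $P$, and a number $\sigma>0$ such that the metric
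\[
g_1:=U^{4/3}g_0+\sigma^2U^{-2/3}g_{\Sp^2}
\]
on $\Sp^3\times\Sp^2$ satisfies $\Ric\ge g_1$.
\end{lemma}

\begin{proof}
\textbf{Step 1.} \emph{The curvature.}\\
Write $U=e^{3u/2}$, $g_B=e^{2u}g_0$ and $\phi=\sigma e^{-u/2}$, so that $g_1=g_B+\phi^2g_{\Sp^2}$. The formulas for a conformal change in dimension three give
\begin{align*}
\Ric_{g_B}&=2g_0-\nabla^2u+du\otimes du-(\Delta u+\abs{du}^2)g_0,\\
\phi^{-1}\nabla^2_{g_B}\phi&=-\tfrac12\nabla^2u+\tfrac54\,du\otimes du-\tfrac12\abs{du}^2g_0 .
\end{align*}
By the warped product formulas \cite[9.106]{Besse}, the mixed Ricci curvatures of $g_1$ vanish, and the horizontal part is
\[
\Ric_{g_B}-2\phi^{-1}\nabla^2_{g_B}\phi=(2-\Delta u)g_0-\tfrac32\,du\otimes du\ge\Big(2-\frac23\frac{\Delta U}U\Big)g_0 .
\]
This is at least $g_B=U^{4/3}g_0$ provided that
\begin{equation}\label{eq:U}
2U-\tfrac23\Delta U\ge U^{7/3}.
\end{equation}
On unit vertical vectors the Ricci curvature is $\phi^{-2}-\phi^{-1}\Delta_{g_B}\phi-\phi^{-2}\abs{d\phi}^2_{g_B}$. The last two terms do not depend on $\sigma$. So, once $U$ is fixed, this quantity exceeds $1$ for small $\sigma$.

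\smallskip
\textbf{Step 2.} \emph{A solution of \eqref{eq:U}.}\\
For $a\in(0,1)$ and $p\in\Sp^3$ let
\[
B_p(x):=\Big(\frac{\sqrt{1-a^2}}{1-a\langle p,x\rangle}\Big)^{1/2}.
\]
The metric $B_p^4g_0$ is the pull-back of $g_0$ by a M\"obius transformation. Hence $-\Delta B_p+\frac34B_p=\frac34B_p^5$. Set
\[
U:=1+\gamma\sum_{p\in P}B_p,\qquad\gamma:=T\Big(\frac{1-a}{1+a}\Big)^{1/4}.
\]
Since $\gamma B_p(p)=T$, we have $U>T$ on $P$. If $N$ is the cardinality of $P$, convexity gives
\[
2U-\tfrac23\Delta U\ge2+\frac\gamma2\sum_{p\in P}B_p^5\ge2+\frac{(U-1)^5}{2(\gamma N)^4}.
\]
The function $(t^{7/3}-2)_+/(t-1)^5$ is bounded on $(1,\infty)$, and $\gamma\to0$ as $a\to1$. So \eqref{eq:U} holds for $a$ close to $1$.
\end{proof}

\subsection{Construction of the maps}

\begin{proof}[Proof of Theorem \ref{thm:counter}]
Put $m=n-5$ and $d=n-k-2$, so that $m\ge d\ge2$. Fix $\rho\in(0,1/10]$. We construct a metric with $\Ric\ge g$ and a map whose fibres have normalized size at most $C(n,k)\rho$. The theorem then follows by dividing the metric by $n-1$ and taking $\rho$ small.

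\smallskip
\textbf{Step 1.} \emph{The metric.}\\
Define $\Pi:\Sp^3\to\R^3$ and $\iota_\pm:\R^3\to\Sp^3$ by
\[
\Pi(b):=\frac{(b_1,b_2,b_3)}{1+\abs{b_4}},\qquad\iota_\pm(x):=\frac{(2x,\pm(1-\abs x^2))}{1+\abs x^2}.
\]
The map $\Pi$ is Lipschitz, with values in the closed unit ball, and $\Pi(b)=x$ implies $b\in\{\iota_+(x),\iota_-(x)\}$. The maps $\iota_\pm$ are smooth and $2$-Lipschitz.

Let $P$ be the finite set of points $\iota_\pm(x)$ with $x\in\rho\Z^3$ and $\abs x\le2$. Apply Lemma \ref{lem:metric} with $T=\rho^{-3/2}$, and give $M$ the product metric $g=g_1+g_{\Sp^m}$. Since $m\ge2$, we have $\Ric\ge g$. Moreover
\begin{equation}\label{eq:volume}
\vol(M)=4\pi\sigma^2\abs{\Sp^m}\int_{\Sp^3}U^{4/3}\,d\vol_{g_0}\ge4\pi\sigma^2\abs{\Sp^m}\abs{\Sp^3}.
\end{equation}
Choose $r\in(0,\rho/4)$ so that $U\ge T$, that is $U^{-2/3}\le\rho$, on the $4r$-neighbourhood of $P$.

\smallskip
\textbf{Step 2.} \emph{The map.}\\
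Let $\Psi$ be a smooth increasing diffeomorphism of $\R$ with $\Psi(t+\rho)=\Psi(t)+\rho$, such that
\begin{equation}\label{eq:stairs}
\big|\{t\in[0,\rho]:\operatorname{dist}(\Psi(t),\rho\Z)>r\}\big|\le\rho^2 .
\end{equation}
Its graph is a steep staircase. Write points of $\Sp^m$ as $z=(z_0,\dots,z_m)$, and define the Lipschitz map $f:M\to\R^3\times\R^{k-3}$ by
\[
f(b,\omega,z):=\Big(\big(\Psi^{-1}(\Pi_i(b))-\rho z_0\big)_{i=1,2,3},\ (z_1,\dots,z_{k-3})\Big).
\]

Fix $(y,y')\in\R^3\times\R^{k-3}$ with non-empty fibre. Put
\[
x(t):=\big(\Psi(y_i+\rho t)\big)_{i=1,2,3},\qquad b_\pm(t):=\iota_\pm(x(t)),\qquad t\in[-1,1],
\]
and let $Z:=\{z\in\Sp^m:(z_1,\dots,z_{k-3})=y'\}$. The fibre is contained in $\Gamma_+\cup\Gamma_-$, where
\[
\Gamma_\pm:=\{(b_\pm(z_0),\omega,z):\omega\in\Sp^2,\ z\in Z\}.
\]
If $Z$ is a point, the $\Gamma_\pm$ are closed surfaces. Since $2<n-k$, they have zero $\Haus^{n-k}$ measure and zero content $\Mink_k$. Otherwise $Z$ is a round $d$-sphere of radius $R\le1$, and the $\Gamma_\pm$ are smooth closed submanifolds of dimension $n-k$.

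\smallskip
\textbf{Step 3.} \emph{The size of the fibres.}\\
Each coordinate of $x(t)$ increases by exactly $2\rho$ on $[-1,1]$. So $x$ has length at most $6\rho$, and $b_\pm$ has $g_0$-length at most $12\rho$. Since the fibre is non-empty, $\abs{x(t)}\le1$ for some $t$, and hence $\abs{x(t)}\le1+6\rho$ for all $t$.

By \eqref{eq:stairs}, outside a set of $t$ of measure at most $6\rho$, the point $x(t)$ is within $\sqrt3\,r$ of a point of $\rho\Z^3$. That lattice point has norm less than $2$. For these $t$, the point $b_\pm(t)$ is within $4r$ of $P$. Since $U\ge1$ everywhere, we obtain
\begin{equation}\label{eq:curve}
\int_{-1}^1\Big(U(b_\pm(t))^{-2/3}+\abs{b_\pm'(t)}\Big)\,dt\le6\rho+2\rho+12\rho=20\rho .
\end{equation}

The metric induced on $\Gamma_\pm\cong\Sp^2\times Z$ is
\[
\sigma^2U^{-2/3}g_{\Sp^2}+g_Z+U^{4/3}\abs{b_\pm'}^2\,dz_0^2,
\]
and $\abs{dz_0}\le1$ on $Z$. The image of the volume of $Z$ under $z_0$ has density $\abs{\Sp^{d-1}}R(R^2-t^2)^{(d-2)/2}\le\abs{\Sp^{d-1}}$ on $(-R,R)$. Therefore, by \eqref{eq:curve},
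\begin{align*}
\Haus^{n-k}(\Gamma_\pm)&\le4\pi\sigma^2\int_ZU^{-2/3}\sqrt{1+U^{4/3}\abs{b_\pm'}^2}\;d\vol_Z\\
&\le4\pi\sigma^2\int_Z\big(U^{-2/3}+\abs{b_\pm'}\big)\,d\vol_Z\le4\pi\sigma^2\abs{\Sp^{d-1}}\cdot20\rho .
\end{align*}
Together with \eqref{eq:volume}, this gives
\[
\frac{\Haus^{n-k}(\Gamma_+)+\Haus^{n-k}(\Gamma_-)}{\vol(M)}\le\frac{40\,\abs{\Sp^{d-1}}}{\abs{\Sp^m}\abs{\Sp^3}}\,\rho .
\]
For a smooth closed submanifold of codimension $k$, the lower limit defining $\Mink_k$ is a limit and equals the normalized volume. So the right-hand side bounds both the normalized Hausdorff measure and the Minkowski content of the fibre.
\end{proof}

\end{document}
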